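# Quillen metrics for Kähler metrics with cone singularities along a divisor

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct the holomorphic analytic torsion of Kähler metrics with cone singularities along a smooth divisor, in every dimension and with coefficients in any holomorphic vector bundle. This covers Kähler–Einstein edge metrics. We prove the Bismut–Gillet–Soulé anomaly and curvature formulas in this setting. The spectral Quillen metric equals the renormalized limit of smooth Quillen metrics, up to a universal characteristic number of the divisor. On curves we allow all cone angles, compute the constant, and deduce an exact conical bosonization formula.

## 1. Introduction

### Known results

Bismut, Gillet and Soulé [BGS] proved the anomaly and curvature formulas for the Quillen metric of smooth Kähler metrics. Ma [Ma] treated orbifolds, which allows cone angles $2\pi/k$. See [FP, TZ] for orbifold curves.

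For general cone angles, the results I know in complex dimension one are the following.

- Kalvin [Ka] proved the anomaly formula, with its constant, for the scalar Laplacian.
- Kokotov and Korikov [KK] treated spinors for flat metrics with angles $4\pi$. They obtained a bosonization formula, up to an undetermined constant, for their Szegő self-adjoint extension.
- For families of conical curves, Schumacher and Trapani [ST] used a non-spectral substitute for the Quillen metric.

In higher dimensions, edge metrics have a de Rham torsion [MV] and a families index theorem [AG]. I know of no corresponding anomaly or curvature theorem for holomorphic torsion.

Kokotov and Korikov ask whether their formula can be derived by smoothing the cones, how the Szegő extension would then arise, and whether there is a higher-dimensional theory [KK, Remarks 3.8, 3.9]. We develop such a theory and use it to answer the first two questions.

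### Setting

Let $X$ be a compact Kähler manifold of dimension $n=m+1$ and $E$ a holomorphic vector bundle. Let $D$ be a smooth divisor with defining section $s_D$ and normal bundle $N$. Fix
$$\beta>0,\qquad -\beta<a<1,\qquad\text{with }\beta<1\text{ if }n\ge2 .$$
Different components of $D$ may have different $(\beta,a)$; their contributions are added. The letter $\delta$ denotes a small positive constant that may decrease from line to line.

We use charts $(z,w)\in\mathbb C\times\mathbb C^m$ with $D=\{z=0\}$. For $\varepsilon\ge0$ put $\langle z\rangle=(|z|^2+\varepsilon^{2/\beta})^{1/2}$ and $\varrho=\langle z\rangle^\beta$. A function is $O_b(\varrho^\gamma)$ if all its derivatives by $\langle z\rangle\partial_z$, $\langle z\rangle\partial_{\bar z}$, $\partial_w$, $\partial_{\bar w}$ are $O(\varrho^\gamma)$, uniformly in $\varepsilon$. For $\varepsilon=0$ we write $O_b(r^\gamma)$.

**Definition.** A *cone pair* $(\omega,h)$ consists of a Kähler form and a Hermitian metric on $E$, both over $X\setminus D$, such that near $D$
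$$\omega=\omega_1+i\partial\bar\partial(r^2+v),\qquad h=|s_D|^{2a}(h_1+V),\qquad r=|s_D|^\beta. \tag{1}$$
Here $|\cdot|$ and $h_1$ are smooth metrics, $v=O_b(r^{2+\delta})$ and $V=O_b(r^\delta)$. The form $\omega_1$ is a smooth closed real $(1,1)$-form that is positive on $D$. If $n=1$ we take $\omega_1=0$.

The cone angle is $2\pi\beta$. Any real $a$ can be moved into the allowed range by replacing $E$ with $E(kD)$.

Examples are flat conical metrics on curves and, for $\beta<1$, the metrics $\omega_0+c\,i\partial\bar\partial|s_D|^{2\beta}$ with $\omega_0$ Kähler and $c>0$ small. The Kähler–Einstein edge metrics of [JMR, Theorem 2 and §4] are also examples. Their potentials have the local form
$$a_0(w)+\operatorname{Re}(za_1(w))+a_2(w)|z|^{2\beta}+O_b(r^{2+\delta})$$
with smooth coefficients and $a_2>0$, and a partition of unity gives (1).

Let $d$ be $\bar\partial$ acting on those $E$-valued $L^2$ $(0,q)$-forms that are integrable on $X$ and whose $\bar\partial$, *as a current on $X$*, is $L^2$. Put $\mathcal D=d+d^*$ and $\Delta=\mathcal D^2$. We use the volume form $(\omega/2\pi)^n/n!$. On a curve with $\omega=ig\,dz\wedge d\bar z$, the operator on sections is $\Delta=-(gh)^{-1}\partial_zh\partial_{\bar z}$, as in [KK].

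Fix $0\ne\sigma\in\bigotimes_q(\det H^q(X,E))^{(-1)^q}$. Omitting zero eigenvalues, set
$$\zeta(s)=-\sum_q(-1)^qq\operatorname{Tr}\Delta_q^{-s},\qquad \mathcal L(\omega,h)=\log\|\sigma\|^2_{\rm Quillen}=\log|\sigma|^2_{L^2}+\zeta'(0).$$

**Smoothing.** Fix smooth functions $\Phi,\Psi,\chi$ on $[0,\infty)$ that equal $y^\beta,\ y^a,\ 1$ for $y\geq1$, with $(y\Phi')'>0$, $\Psi>0$, and $\chi=0$ near $0$. Put
$$k_\varepsilon(y)=\varepsilon^2\Phi(y\varepsilon^{-2/\beta}),\qquad b_\varepsilon(y)=\varepsilon^{2a/\beta}\Psi(y\varepsilon^{-2/\beta}).$$
In (1), replace $r^2$ by $k_\varepsilon(|s_D|^2)$ and $|s_D|^{2a}$ by $b_\varepsilon(|s_D|^2)$, and multiply $v,V$ by $\chi(|s_D|^2\varepsilon^{-2/\beta})$. For $0<\varepsilon\le\varepsilon_0$ this gives a smooth Kähler pair $(\omega_\varepsilon,h_\varepsilon)$, equal to $(\omega,h)$ where $r\ge\varepsilon$. On curves, regularization by smoothing is used in [EKZ, KK].

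### Results

**Theorem 1 (existence and anomaly formula).** *Let $(\omega,h)$ be a cone pair.*

1. *The operator $\Delta$ has discrete spectrum and kernel $H^\bullet(X,E)$, and $\Delta_\varepsilon\to\Delta$ in the norm resolvent sense.*
2. *The function $\zeta$ continues meromorphically to $\operatorname{Re}s>-\delta$, with at most a simple pole at $s=1$. Thus the Quillen metric is defined.*
3. *We have $\mathcal L(\omega_\varepsilon,h_\varepsilon)=\kappa\log\varepsilon+\mathcal L_*+O(\varepsilon^\delta)$, where $\kappa$ is a characteristic number of $(D,N,E)$. There is a series $R_{\beta,a}\in\mathbb R[[x]]$, depending only on $\beta,a,\Phi,\Psi$, such that*
$$\mathcal L(\omega,h)=\mathcal L_*+\int_D\operatorname{Td}(TD)\operatorname{ch}(E)\,R_{\beta,a}(c_1(N)).$$

The smooth anomaly formula expresses differences of $\mathcal L$ as integrals of the Bott–Chern class of $\operatorname{Td}\cdot\operatorname{ch}$. So for any smooth Kähler pair $(\omega_0,h_0)$, with FP denoting the finite part,
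$$\mathcal L(\omega,h)-\mathcal L(\omega_0,h_0)=\operatorname*{FP}_{\varepsilon\to0}\int_X\widetilde{\operatorname{Td}\operatorname{ch}}(\omega_0,h_0;\omega_\varepsilon,h_\varepsilon)+\int_D\operatorname{Td}(TD)\operatorname{ch}(E)R_{\beta,a}(c_1(N)).$$

**Theorem 2 (curvature formula).** *Let $\pi:X\to B$ be a proper holomorphic submersion, Kähler locally over $B$, and let $D\subset X$ be a divisor that is smooth over $B$. Let the fibres carry cone pairs of fixed type $(\beta,a)$ that depend smoothly on the base, with the base coordinates counted among the $w$ in the $O_b$ conditions. Then the Quillen metric on $\det R\pi_*E$ is continuous. Its first Chern current is the $(1,1)$-part of*
$$\pi_*\big[\operatorname{Td}(T_{X/B},\omega)\operatorname{ch}(E,h)\big]+(\pi|_D)_*\Big[\operatorname{Td}(T_{D/B},\omega_1)\operatorname{ch}(E,h_1)\,\frac{\operatorname{Td}(x)-\operatorname{Td}(\beta x)e^{ax}}{x}\Big].$$
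*Here $x=c_1(N,|\cdot|)$ and $\operatorname{Td}(x)=x/(1-e^{-x})$. The first bracket is a form on $X\setminus D$ that is locally integrable on $X$.*

Now let $X$ be a curve, $E$ a line bundle, and $(\omega_0,h_0)$ a smooth pair. Put
$$\mathbf u=\Big(\log\frac\omega{\omega_0},\log\frac h{h_0}\Big),\qquad \mathbf c=\big(c_1(TX,\omega),c_1(E,h)\big),$$
and define $\mathbf c_0$ likewise. Let $\langle\cdot,\cdot\rangle$ be the symmetric bilinear form with $\langle x,x\rangle=\frac1{12}x_1^2+\frac12x_1x_2+\frac12x_2^2$. At $P\in D$ choose $z$ with $\omega\sim i\partial\bar\partial|z|^{2\beta_P}$. Set $\nu_P=(\beta_P-1,a_P)$ and $\mathbf u(P)=\lim_{z\to0}(\mathbf u-\nu_P\log|z|^2)$.

**Theorem 3 (curves, all angles).** *We have*
$$\mathcal L(\omega,h)-\mathcal L(\omega_0,h_0)=\int_{X\setminus D}\langle\mathbf u,\mathbf c+\mathbf c_0\rangle-\sum_P\langle\mathbf u(P),\nu_P\rangle+\sum_P\mathsf C(\beta_P,a_P).$$
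*In terms of the Barnes function $Z_\beta(s,x)=\sum_{j,k\ge0}\big(j+\frac{k+x}\beta\big)^{-s}$ and the Riemann function $\zeta_R$, the constant is*
$$\mathsf C(\beta,a)=\partial_sZ_\beta(0,1-a)+\partial_sZ_\beta(0,a+\beta)-2\zeta_R'(-1)+\frac{\log\beta}6+\frac{1-\beta}{12}.$$

For the trivial Hermitian bundle this is Kalvin's formula in a different normalization.

**Corollary 4 (bosonization).** *Let $\omega$ have arbitrary cone angles $2\pi\beta_P$. Let $S$ be a spin bundle with the induced metric, with characteristic $[p,q]$ and $h^0(S)=0$. Let $\mathbb B$ be the period matrix. Then*
$$\det\Delta_S\Big(\frac{\det{}'\Delta_{\mathcal O}}{\operatorname{Area}\cdot\det\operatorname{Im}\mathbb B}\Big)^{1/2}=c\,\big|\theta[p,q](0)\big|^2\prod_P e^{-\mathsf C(\beta_P,\frac{1-\beta_P}2)-\frac12\mathsf C(\beta_P,0)},$$
*where $c$ is the constant in the smooth Bost–Nelson formula* [BN]. *The operator $\Delta_S$, which is the limit of the smoothed operators, is the Szegő extension.*

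The main step is Proposition 9. It shows that the $\varepsilon$-derivative of the torsion, cut off at heat time $t$, is a characteristic number depending only on $t/\varepsilon^2$, up to an error that is *uniform in $t$*. No singular heat kernel has to be constructed.

The higher coefficients of $R_{\beta,a}$ are given by the integral (12). I do not evaluate them in closed form. They play no role in Theorem 2, or in comparing two cone pairs of the same type.

## 2. Preliminaries

Write $|s_D|^2=|z|^2e^{-\varphi(z,w)}$ and $\varphi(w)=\varphi(0,w)$. Taylor expansion in $z$ gives a local potential for $\omega_\varepsilon$, and the metric $h_\varepsilon$, in the forms
$$\begin{gathered}k_\varepsilon(|z|^2e^{-\varphi(w)})+\psi_0(w)+2\operatorname{Re}(z\psi_1(w))+O_b(\varrho^{2+\delta}),\\ b_\varepsilon(|z|^2e^{-\varphi(w)})\big(h_1(0,w)+O_b(\varrho^\delta)\big).\end{gathered}\tag{2}$$
The errors obey the same bounds after applying $\varepsilon\partial_\varepsilon$. If $n=1$, then $\psi_0=\psi_1=0$. If $n\ge2$, we take $\delta<1/\beta-1$.

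In the frame $(\langle z\rangle^{1-\beta}\partial_z,\partial_w)$, the matrix of $\omega_\varepsilon$ is therefore a bounded, uniformly positive, block diagonal matrix plus $O_b(\varrho^\delta)$. This proves that $\omega_\varepsilon$ is Kähler. Its class is independent of $\varepsilon$.

Let $\mathsf N$ be the degree operator and $\Pi$ the harmonic projection. Define
$$L_t=\log|\sigma|^2_{L^2}-\int_t^\infty\operatorname{Str}\big(\mathsf N(e^{-u\Delta}-\Pi)\big)\frac{du}u .$$
Suppose the eigenvalue counting function grows polynomially. Then $\Gamma(s)\zeta(s)=s\int_0^\infty t^{s-1}(L_t-\log|\sigma|^2)\,dt$ for large $\operatorname{Re}s$. Hence an expansion
$$L_t=A/t-B(\log t+\gamma)+\mathcal L+O(t^\delta),\tag{3}$$
with $\gamma$ Euler's constant, gives the continuation in Theorem 1(2). It also identifies $\mathcal L$ with $\log\|\sigma\|^2_{\rm Quillen}$.

We use the following facts about smooth Kähler pairs from [BGS].

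- Expansion (3) holds with error $O(t)$. The coefficients $A,B$ depend only on the Kähler class and the Chern classes.
- If the inner product on forms varies as $\langle G\cdot,\cdot\rangle$, and $Q=G^{-1}\dot G$, then
$$\dot L_t=\operatorname{Str}(Qe^{-t\Delta}).\tag{4}$$
This is the integrated form of the identities $\big(\operatorname{Str}\mathsf Ne^{-t\Delta}\big)^{\cdot}=t\partial_t\operatorname{Str}(Qe^{-t\Delta})$ and $(\log|\sigma|^2)^{\cdot}=\operatorname{Str}(Q\Pi)$.
- Theorems 2 and 3 hold when $D$ is empty.

## 3. Uniform estimates

**Lemma 5.** *Let $c_0,\ c_1,\ c_0+c_1>-1$. On a bounded disc, the operator with kernel $\langle z\rangle^{c_0}(z-z')^{-1}\langle z'\rangle^{c_1}$ is bounded in the Schatten class $S_4$, uniformly for $0\le\varepsilon\le1$.*

*Proof.* Decompose the operator into blocks using the sets $\{2^{-j-1}<\langle z\rangle\le2^{-j}\}$. For $j\ge k+2$, the $(j,k)$ block has Hilbert–Schmidt norm at most
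$$C2^{-(j-k)(c_0+1)}2^{-k(c_0+c_1+1)}.$$
The case $k\geq j+2$ is symmetric. The Cauchy transform on a disc maps $L^2$ to $H^1$, so it lies in $S_4$. By scaling, the blocks with $|j-k|\le1$ have $S_4$ norm at most $C2^{-j(c_0+c_1+1)}$. These bounds are summable. ∎

For $(c_0,c_1)=(a+\beta-1,-a)$, this operator is the Cauchy transform $\mathcal C$ from $(0,1)$-forms to sections, in our weighted norms. Either exponent can be lowered slightly.

Fix a cone pair on $\mathbb P^1$ with trivial bundle and $D=\{0\}$, equal to $(i\partial\bar\partial|z|^{2\beta},|z|^{2a})$ for $|z|^\beta\le20$. For $0<\eta\le1$, let $M_\eta$ be the product of its smoothing at scale $\eta$ with a large flat torus of dimension $m$. On $M_\eta$ we define $\varrho$ using $\eta$ in place of $\varepsilon$.

Call a smooth, positive, degree-preserving endomorphism $G$ of the bundle of forms *admissible* if $G$, $G^{-1}$ and $\nabla_wG$ are bounded by a fixed constant. The inner product $\langle G\cdot,\cdot\rangle$ has Dirac operator $\mathcal D_G=d+G^{-1}d^*G$.

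**Lemma 6.** *The estimates*
$$\#\{\text{eigenvalues of }\mathcal D^2\le\mu\}\le C(1+\mu)^C,\qquad \|\varrho^{-\delta}u\|\le C(\|\mathcal Du\|+\|u\|)\tag{5}$$
*hold for $\mathcal D_G$ on $M_\eta$, uniformly in $\eta$ and admissible $G$. They also hold for $\mathcal D_\varepsilon$ on $X$, uniformly in $\varepsilon$.*

*Proof.* Consider first the factor $\mathbb P^1$. A section $u$ supported in a disc satisfies $u=\mathcal Cdu$, and a $(0,1)$-form supported there satisfies $u=\mathcal C^*d^*u$. Lemma 5 and ordinary ellipticity away from $0$ give (5). Separation of variables then gives (5) on $M_\eta$ for $G=1$.

Now let $G$ be admissible and $u$ smooth, and put $\mathsf E=\|\mathcal D_Gu\|+\|u\|$. Then $\|du\|+\|d^*Gu\|\le C\mathsf E$.

Let $\xi$ be a constant real vector field on the torus. It commutes with $d$, $d^*$ and the product Laplacian $\Delta$. The operators $\xi$, $d$, $d^*$ become bounded after multiplication by $(1+\Delta)^{-1/2}$. Inserting $1=(1+dd^*+d^*d)(1+\Delta)^{-1}$ gives
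$$|\langle\xi Gu,\xi u\rangle|\le C\big(\|u\|^2+\|d^*Gu\|\,\|\xi u\|+\|\xi Gu\|\,\|du\|\big).$$
The left side is at least $c\|\xi u\|^2-C\|u\|\|\xi u\|$. Hence $\|\nabla_wu\|\le C\mathsf E$.

Write $u=u'+u''$, where $u''$ consists of the terms containing $d\bar z$, and write $d=d_z+d_w$. Put $Ju=u'+(Gu)''$. The bundle map $J$ is block triangular and uniformly invertible. Moreover,
$$(d_z+d_z^*)Ju=(du-d_wu)+(d^*Gu-d_w^*Gu).$$
Thus $\|\mathcal D_1Ju\|\le C\mathsf E$. Both estimates now follow from the case $G=1$, the first by min–max.

On $X$, use a partition of unity, taken locally constant near $D$ if $n=1$. Its gradients are uniformly bounded. By (2), the metric in each small chart along $D$ is given by an admissible $G$ on $M_\varepsilon$. ∎

Let $\|F\|$ denote a Schwartz norm of $F$, of an order that may increase from line to line. If $\mathsf A$ is a bundle endomorphism supported in $\{r\le2\eta\}$, then (5) gives
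$$|\operatorname{Str}(\mathsf AF(\mathcal D_G))|\le C\|\mathsf A(\mathcal D_G+i)^{-1}\|\,\|(\mathcal D_G+i)F(\mathcal D_G)\|_{S_1}\le C\eta^\delta\|\mathsf A\|_\infty\|F\|.\tag{6}$$
The same holds on $X$ with $\varepsilon$ in place of $\eta$.

## 4. Spectral convergence

We identify the $L^2$ spaces for different $\varepsilon\geq0$ by pointwise isometries that are the identity where $r\ge\varepsilon$.

**Proposition 7.** *Theorem 1(1) holds, and $L_t(\omega_\varepsilon,h_\varepsilon)\to L_t(\omega,h)$ for every $t>0$.*

*Proof. A core.* Near $D$, the coefficients of forms carry the weights $|z|^{2(a+\beta-1)}$ and $|z|^{2a}$.

If $\beta<1$, both exponents $a+\beta-1$ and $a$ lie in $(-1,1)$. So $L^2\subset L^1$, and $d$ is closed. The weights are Muckenhoupt $A_2$ weights, so mollification in charts shows that smooth forms on $X$ are a core.

If $n=1$, the $L^2$ $(0,1)$-forms are integrable, and a section in the domain supported near a cone point satisfies $u=\mathcal Cdu$. So $d$ is again closed. Approximate $du$ by smooth forms vanishing near $D$ and apply Lemma 5. This shows that these forms, together with smooth sections holomorphic near $D$, are a core.

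*Cohomology.* The Cauchy transforms in $z$ and in each $w_j$ are bounded in the weighted norms. The usual proof of the Dolbeault lemma therefore applies. The local domains of $d$ form a fine resolution of $\mathcal O(E)$, so the cohomology of $d$ is $H^\bullet(X,E)$. Every class has a representative in the core.

*Convergence of graphs.* We check two properties.

(a) If $u$ is in the core, then $(u,d_\varepsilon u)\to(u,du)$. Indeed, the $\varepsilon$-norms of $u$ and $\bar\partial u$ on $\{r\le\varepsilon\}$ tend to zero.

(b) Every weak limit of pairs $(u_\varepsilon,d_\varepsilon u_\varepsilon)$ lies in the graph of $d$. For $\beta<1$, Cauchy–Schwarz shows that both entries have uniformly small $L^1$ mass near $D$, so they converge as currents on $X$. For $n=1$ this argument applies to $d_\varepsilon u_\varepsilon$, and after a cutoff we use $u_\varepsilon=\mathcal Cd_\varepsilon u_\varepsilon$.

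By (a) and (b), the orthogonal projections onto the graphs converge weakly, hence strongly. Their diagonal blocks are $(1+d^*d)^{-1}$ and $1-(1+dd^*)^{-1}$. Since
$$(1+\Delta)^{-1}=(1+d^*d)^{-1}+(1+dd^*)^{-1}-1,$$
the resolvents converge strongly.

By (5) and Rellich's theorem away from $D$, the sequence $(1+\Delta_{\varepsilon_j})^{-1}u_j$ is precompact whenever $u_j$ is bounded and $\varepsilon_j\to0$. For self-adjoint operators, this upgrades strong convergence to norm convergence, with compact limit.

Thus the eigenvalues converge. The kernels have constant dimension, so there is a uniform spectral gap and the harmonic projections converge. By (a), $|\sigma|_{L^2}$ converges. The counting bound in (5) passes to the limit and gives dominated convergence for $L_t$. ∎

## 5. The variation is a characteristic number

Let $Q_\varepsilon$ be the endomorphism in (4) for the derivative $\varepsilon\partial_\varepsilon$. It is uniformly bounded and supported in $\{r\le\varepsilon\}$. Put
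$$f(t,\varepsilon)=\operatorname{Str}(Q_\varepsilon e^{-t\Delta_\varepsilon})=\varepsilon\partial_\varepsilon L_t(\omega_\varepsilon,h_\varepsilon).$$
The coefficients $A,B$ in (3) do not depend on $\varepsilon$. So the heat expansion of $f$ has no negative powers of $t$, and its constant term is $f(0,\varepsilon)=\varepsilon\partial_\varepsilon\mathcal L(\omega_\varepsilon,h_\varepsilon)$.

**Lemma 8.** *On $M_\eta$, each derivative of $G\mapsto F(\mathcal D_G)$ is bounded by $C\|F\|$ from the supremum norm to the trace norm. The bound is uniform in $\eta$ and in $\|G-1\|_\infty\le\frac12$.*

*Proof.* By Lemma 6 and the uniform gap of Proposition 7, the partial inverse $d^{-1}$ for $G=1$ is uniformly bounded in some Schatten class $S_l$, with $l$ an integer.

If $P$ is an orthogonal projection, the $G$-orthogonal projection onto its range is $P_G=(PGP+1-P)^{-1}PG$. The partial inverse of $d$ for the metric $G$ is
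$$d_G^{-1}=(1-P_G^{\ker d})\,d^{-1}P_G^{\operatorname{im}d}.$$
Let $T$ be the sum of $G^{1/2}d_G^{-1}G^{-1/2}$ and its adjoint. These formulas show that all derivatives of $T$ are bounded in $S_l$. We have
$$F(\mathcal D_G)=F(0)\Pi_G+G^{-1/2}T^l\tilde F(T)G^{1/2}.$$
Here $\tilde F$ is smooth, compactly supported, and equal to $y^{-l}F(1/y)$ on an interval containing the spectrum of $T$. The Fourier and Duhamel formulas bound the derivatives of $\tilde F(T)$ in operator norm. Finally, $\Pi_G=P_G^{\ker d}-P_G^{\operatorname{im}d}$ has fixed finite rank, so each of its derivatives has bounded norm and bounded rank. ∎

**Proposition 9.** *There are series $\Lambda_\tau\in\mathbb R[[x]]$ for $\tau\ge0$, depending only on $\beta,a,\Phi,\Psi$, such that*
$$\lambda(\tau)=\int_D\operatorname{Td}(TD)\operatorname{ch}(E)\Lambda_\tau(c_1(N))$$
*satisfies*
$$|f(t,\varepsilon)-\lambda(t/\varepsilon^2)|\le C\varepsilon^\delta\qquad(0\le t\le1).\tag{7}$$
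*Moreover, $\lambda(\tau)=O(\tau^{-\delta})$ as $\tau\to\infty$, and $\lambda(\tau)=\lambda(0)+O(\tau^\delta)$ as $\tau\to0$.*

At length scale $\rho$, the trace is a sum of about $\rho^{-2m}$ local contributions. So we need cancellation to order $\rho^{2m}$. We obtain it by adapting Gilkey's invariant-theory proof of the local Riemann–Roch theorem [Gi] to the directions along $D$.

*Proof.* In Steps 1–4, $F$ is an even Schwartz function whose Fourier transform is supported in $[-1,1]$.

**Step 1. A local functional.** Let $\Omega=\{|z|^\beta\le10,\ |w|\le10\}\subset M_\eta$. A *datum* is a tuple $\mathbf x=(K,H,\dot K,\dot H,\phi)$ of smooth functions on $\Omega$. The entries $H,\dot H$ are Hermitian matrices and the others are real. We require $\dot K,\dot H$ to be supported in $\{|z|^\beta\le2\eta\}$.

Let $\|\mathbf x\|$ be the supremum, measured in the metric of $M_\eta$, of $i\partial\bar\partial K$, $H$, $i\partial\bar\partial\dot K$, $\dot H$, $\phi$ and their first $w$-derivatives.

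A small datum defines a Kähler potential and a bundle metric
$$k_\eta(|z|^2)+|w|^2+K,\qquad b_\eta(|z|^2)(1+H).$$
It also defines variations of these, namely $\eta\partial_\eta k_\eta+\dot K$ and $\eta\partial_\eta b_\eta+b_\eta\dot H$. This determines $G$ and $Q=G^{-1}\dot G$ by smooth pointwise formulas.

Fix a smooth radial function $\chi_0(w)\ge0$ of integral one, supported in the unit ball. Cut $G$ off to $1$ near $\partial\Omega$ and set
$$\mathcal F(\mathbf x)=\operatorname{Str}\big((1+\phi)\chi_0\,Q\,F(\mathcal D_G)\big).$$
By finite propagation speed, the cutoff does not affect $\mathcal F$.

On a fixed ball of data, (6) bounds $\mathcal F$ by $C\eta^\delta\|F\|$, and Lemma 8 bounds all its derivatives by $C\|F\|$. Interpolation along lines and polarization give, on a smaller ball,
$$\|d^k\mathcal F\|\le C_k\eta^{\delta}\|F\|.\tag{8}$$

**Step 2. Cancellation.** The functional $\mathcal F$ is invariant under $U(m)$ acting on $w$, and under constant unitary changes of frame in $E$.

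It vanishes on data independent of $w_m$. For such data the metric on $\Omega$ has a flat factor $\mathbb C$. The odd involution $d\bar w_m\wedge+(d\bar w_m\wedge)^*$ commutes there with $Q$ and $\Delta$. By finite propagation speed it commutes locally with $F(\mathcal D_G)$, so the pointwise supertrace is zero.

Complexify the multilinear form $d^k\mathcal F(0)$. Evaluate it on data
$$\mathbf y_i(z)\,\ell_i(w)^{p_i}\,\overline{\ell_i'(w)}^{\,q_i},\qquad i=1,\dots,k,$$
where $\ell_i,\ell_i'$ are linear forms. Such data span all data of bidegree $(p_i,q_i)$ in $w$. We claim:

$(\ast)$ *The value is zero unless the $\ell_i$ with $p_i>0$ span $(\mathbb C^m)^*$, and so do the $\ell'_i$ with $q_i>0$.*

Suppose the first family does not span. After a rotation, none of its members involves $w_m$. Invariance under $w_m\mapsto e^{i\theta}w_m$ then kills every term containing $\bar w_m$. The remaining term is independent of $w_m$, so it vanishes too. The argument for the second family is the same.

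Give bidegree $(p,q)$ the *weight* $e=\min(p,1)+\min(q,1)$. By $(\ast)$, the form $d^k\mathcal F(0)$ vanishes on bihomogeneous data of total weight less than $2m$.

**Step 3. Rescaling.** For each $P\in D$, choose coordinates centred at $P$ and a frame of $E$ so that in (2)
$$\begin{aligned}\psi_0&=|w|^2+\psi_{22}+O(|w|^5),&\psi_1&=\psi_{02}+O(|w|^3),\\ \varphi&=\varphi_{11}+O(|w|^3),&h_1(0,w)&=1+h_{11}+O(|w|^3).\end{aligned}$$
Double subscripts denote bidegrees in $w$. The conditions on $\psi_0,\varphi,h_1$ are the usual normal forms, and $\psi_{22},\varphi_{11},h_{11}$ represent the curvatures of $TD,N,E$ at $P$.

To normalize $\psi_1$, remove its holomorphic terms by adding a pluriharmonic function to the potential. Remove its terms linear in $\bar w$ by a substitution $w_j\mapsto w_j+zg_j(w)$ with $g_j$ affine. These choices can be made locally smoothly in $P$. We suppress a partition of unity in $P$ from the notation.

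Let $\varepsilon=\eta\rho$ with $\rho$ small, and write $w_P$ for the coordinate $w$ centred at $P$. Near $D$ define
$$\mathcal N_\rho=\rho^{-2m}\int_D\chi_0(w_P/\rho)\,dP,$$
where $dP$ is the volume form that agrees at $P$ with Lebesgue measure in $w_P$. Taking $w_P/\rho$ as the integration variable shows that $\mathcal N_\rho$ is smooth up to $\rho=0$, with $\mathcal N_0=1$ on $D$. Hence $\phi=\mathcal N_\rho^{-1}-1$ and all its $w$-derivatives are $O(\rho)$ where $r\le C\rho$.

Insert the partition of unity $\rho^{-2m}(1+\phi)\chi_0(w_P/\rho)$ into the trace. Rescale by $(z,w)\mapsto(\rho^{1/\beta}z,\rho w)$, dividing $\omega_\varepsilon$ by $\rho^2$ and $h_\varepsilon$ by $\rho^{2a/\beta}$. Finite propagation speed gives the exact identity
$$\operatorname{Str}(Q_\varepsilon F(\rho\mathcal D_\varepsilon))=\rho^{-2m}\int_D\mathcal F(\mathbf x_P)\,dP,\tag{9}$$
where $\mathbf x_P$ is the rescaled datum.

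Taylor expansion in $w$ gives, uniformly in $\eta$,
$$\mathbf x_P=\rho^2\mathbf x^{(2)}+\sum_j\mathbf x_j+O(\rho^{2m+1}),\qquad\|\mathbf x_j\|\le C\rho^{e_j+\delta}.\tag{10}$$
The sum is finite, and $\mathbf x_j$ is bihomogeneous of weight $e_j$. The datum $\mathbf x^{(2)}$ has weight two. For fixed $\eta$ it is a universal linear function of $\psi_{22},\varphi_{11},h_{11}$.

To verify (10), we list all other Taylor terms, writing $k$ for the degree in $w$.

| Source | Size | Weight |
|---|---|---|
| $\psi_0$, $k\ge5$ | $\rho^{k-2}$ | $\le2$ |
| $z\psi_{02}$ and its conjugate | $\rho^{1/\beta}$ | $1$ |
| $z\psi_1$ and its conjugate, $k\ge3$ | $\rho^{1/\beta+k-2}$ | $\le2$ |
| terms from $\varphi,h_1$, $k\ge3$ | $\rho^k$ | $\le2$ |
| errors in (2), and $\phi$ | $\rho^{k+\delta}$ | $\le k$ |

The dotted entries obey the same bounds. The second and third rows use $\beta<1$.

Expand $\mathcal F$ at $0$ to an order greater than $(2m+1)/\delta$ and substitute (10). Terms of total weight less than $2m$ vanish by Step 2. By (8), all remaining terms but one are negligible:
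$$\rho^{-2m}\mathcal F(\mathbf x_P)=\frac1{m!}d^m\mathcal F(0)(\mathbf x^{(2)},\dots,\mathbf x^{(2)})+O(\rho^\delta\eta^\delta\|F\|).$$
When $m=0$, this simply expresses $\|\mathbf x_P\|=O(\rho^\delta)$.

**Step 4. The main term is a Chern–Weil form.** Polarize it and evaluate it on $m$ curvature tensors. Take each of the form $\ell_i^2\overline{\ell_i'}^{\,2}$, $\ell_i\overline{\ell_i'}$ or $\ell_i\overline{\ell_i'}\otimes A_i$, according as it belongs to $TD$, $N$ or $E$.

By $(\ast)$, the resulting polynomial is divisible by $\det(\ell_i)\,\overline{\det(\ell_i')}$. Up to a constant, this factor is the coefficient of $\bigwedge_i d\ell_i\wedge\overline{d\ell_i'}$. The quotient is invariant. It is multilinear in the $A_i$ and in the endomorphisms $\ell_i\otimes\overline{\ell_i'}$ belonging to $TD$. By Weyl's theorem on invariants, it is a linear combination of products of traces.

Thus the main term times $dP$ is a universal polynomial in the Chern forms of $TD,N,E$. We have proved
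$$|\operatorname{Str}(Q_\varepsilon F(\rho\mathcal D_\varepsilon))-I(F,\varepsilon/\rho)|\le C\varepsilon^\delta\|F\|,\qquad|I(F,\eta)|\le C\eta^\delta\|F\|,\tag{11}$$
where $I(F,\eta)$ is a universal characteristic number of $(D,N,E)$.

**Step 5. The heat operator.** If $\rho$ is bounded below, both terms in the first inequality of (11) are $O(\varepsilon^\delta\|F\|)$, by (6) and (8). So (11) holds for all $\rho\ge\varepsilon$.

Now let $F$ be any even Schwartz function. Cutting its Fourier transform into even pieces of unit width gives $F(y)=\sum_{j\ge1}F_j(jy)$. Each $\hat F_j$ is supported in $[-1,1]$, and $\sum_j\|F_j\|$ is bounded by a higher Schwartz norm of $F$. Apply (11) with $j\rho$ in place of $\rho$ and sum. This extends (11) to $F$.

Let $\tau=t/\varepsilon^2$. For $\tau\ge1$, take $\rho=\sqrt t$ and $F(y)=e^{-y^2}$. This proves (7) in that range, for a universal characteristic number $\lambda(\tau)=O(\tau^{-\delta})$.

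For $0<\tau\le1$, take $\rho=\varepsilon$ and $F(y)=e^{-\tau y^2}$. For some $M$ this gives
$$f(\tau\varepsilon^2,\varepsilon)=\lambda(\tau)+O(\varepsilon^\delta\tau^{-M}).$$
We remove the loss $\tau^{-M}$ as follows.

In the metric $\varepsilon^{-2}\omega_\varepsilon$, a unit neighbourhood of $\operatorname{supp}Q_\varepsilon$ is covered by $O(\varepsilon^{-2m})$ charts in which all data have uniformly bounded derivatives. By the ordinary heat expansion, for each $k$ the function $f(\tau\varepsilon^2,\varepsilon)$ is a polynomial of degree at most $k$ in $\tau$, plus $O(\varepsilon^{-2m}\tau^{k+1})$.

Put $\tau_0=\varepsilon^{\delta/2M}$. For $\varepsilon/2\le\varepsilon'\le\varepsilon$ consider
$$g(\tau)=f(\tau\varepsilon^2,\varepsilon)-f(\tau\varepsilon'^2,\varepsilon').$$
It is $O(\varepsilon^{\delta/2})$ on $[\tau_0/2,1]$. For a fixed large $k$, it is within $O(\varepsilon^{\delta/2})$ of a polynomial of degree at most $k$ on $[0,\tau_0]$. The supremum of such a polynomial on $[0,\tau_0]$ is at most $C_k$ times its supremum on $[\tau_0/2,\tau_0]$. Hence $g=O(\varepsilon^{\delta/2})$ on all of $[0,1]$.

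Dyadic summation proves (7), with $\lambda(0)=\lim_{\varepsilon\to0}f(0,\varepsilon)$. It also gives $|\lambda(\tau)-\lambda(0)|\le C(\varepsilon^\delta+\tau\varepsilon^{-2m})$. Choosing $\varepsilon$ to be a small power of $\tau$ yields the estimate at $\tau=0$.

**Step 6. The form of $\lambda$.** For $n=1$, $\lambda(\tau)$ is a universal multiple of $\operatorname{rk}E$, as required.

For $\beta<1$, write $\lambda(\tau)=\sum_j\int_Dc_1(N)^jP_j$, where $P_j$ is a polynomial of degree $m-j$ in the Chern classes of $TD$ and $E$. Take a $j$-dimensional abelian variety $A_j$ with an ample line bundle $N$, and embed it in $\mathbb P(N\oplus\mathcal O)$ with normal bundle $N$. Define the coefficient $\Lambda_{\tau,j}$ to be $\lambda(\tau)/\int_{A_j}c_1(N)^j$ for this example, with $E=\mathcal O$.

Now take the product with a projective manifold $Y$ of dimension $m-j$ carrying a bundle $E'$. By the McKean–Singer formula, $f$ is multiplied by $\chi(Y,E')$. Since $TA_j$ is trivial,
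$$\int_YP_j(TY,E')=\Lambda_{\tau,j}\int_Y\operatorname{Td}(TY)\operatorname{ch}(E').$$
The Chern numbers of pairs $(Y,E')$ of fixed dimension and rank satisfy no linear relation [LP]. Therefore $P_j$ is $\Lambda_{\tau,j}$ times the degree $m-j$ part of $\operatorname{Td}\cdot\operatorname{ch}$. These examples also show that each $\Lambda_{\tau,j}$ obeys the stated estimates at $0$ and $\infty$. ∎

## 6. Proofs of Theorems 1 and 2

*Proof of Theorem 1.* Part (1) is Proposition 7. Integrating (7) at $t=0$ gives
$$\mathcal L(\omega_\varepsilon,h_\varepsilon)=\lambda(0)\log\varepsilon+\mathcal L_*+O(\varepsilon^\delta).$$

Let $t\le\varepsilon^2$. By Step 5, $f(t,\varepsilon')-f(0,\varepsilon')=O(t\varepsilon'^{-2m-2})$ for $\varepsilon'\ge\varepsilon$. Integrate from $\varepsilon$ to $\varepsilon_0$ and use (3) at $\varepsilon_0$. This gives
$$L_t(\omega_\varepsilon,h_\varepsilon)=\frac At-B(\log t+\gamma)+\lambda(0)\log\varepsilon+\mathcal L_*+O(\varepsilon^\delta+t\varepsilon^{-2m-2}).$$

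By Proposition 7 and (7),
$$L_t(\omega_\varepsilon,h_\varepsilon)-L_t(\omega,h)=\int_0^\varepsilon f(t,\varepsilon')\frac{d\varepsilon'}{\varepsilon'}=\frac12\int_{t/\varepsilon^2}^\infty\lambda(\tau)\frac{d\tau}\tau+O(\varepsilon^\delta).$$

Define, coefficient by coefficient,
$$R_{\beta,a}=-\frac12\int_0^\infty\big(\Lambda_\tau-\mathbf 1_{\tau<1}\Lambda_0\big)\frac{d\tau}\tau-\frac\gamma2\Lambda_0.\tag{12}$$
Choose $\varepsilon=t^{1/(2m+3)}$ and subtract the two preceding formulas for $L_t$. The terms in $\log\varepsilon$ cancel, and we obtain
$$L_t(\omega,h)=\frac At-\Big(B-\frac{\lambda(0)}2\Big)(\log t+\gamma)+\mathcal L_*+\int_D\operatorname{Td}(TD)\operatorname{ch}(E)R_{\beta,a}(c_1(N))+O(t^\delta).$$
This has the form (3). It proves parts (2) and (3), with $\kappa=\lambda(0)$. ∎

*Proof of Theorem 2.* The constant in (7) depends only on bounds for the data in (1), so it is locally uniform on the base. Characteristic numbers are locally constant. Hence, for a local frame $\sigma$, the function $\mathcal L(\omega,h)$ is a locally uniform limit of the smooth functions $\mathcal L(\omega_\varepsilon,h_\varepsilon)$ minus constants. By the smooth curvature formula, it remains to find the limit of the currents $\operatorname{Td}(T_{X/B},\omega_\varepsilon)\operatorname{ch}(E,h_\varepsilon)$.

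Work in a chart and put $\xi=\log|z|^2-\varphi(w)$. By (2), the metrics on $T_{X/B}$ and $E$ agree, up to relative errors $O_b(\varrho^\delta)$, with model metrics
$$e^{U_1(\xi)-\varphi}\oplus\omega_1|_{T_{D/B}},\qquad e^{U_2(\xi)}h_1(0,w).$$
In the coframe $dz/\langle z\rangle,\ dw$, the model curvatures are bounded, and the true curvatures differ from them by $O(\varrho^\delta)$. So the characteristic forms differ by $O(\varrho^\delta\langle z\rangle^{-2})$ in the coordinates $(z,w)$. This error is integrable for $\varepsilon=0$, and its mass on $\{r\le\varepsilon\}$ is $O(\varepsilon^\delta)$.

Put $p=1+U_1'$, $q=U_2'$ and $\vartheta=\frac i{2\pi}\partial\xi\wedge\bar\partial\xi$. The normal line and the scalar factor $e^{U_2}$ have first Chern forms $px-p'\vartheta$ and $qx-q'\vartheta$. Since $\vartheta^2=0$, the model characteristic form is
$$\operatorname{Td}(T_{D/B})\operatorname{ch}(E,h_1)\Big(W-\frac{\partial_\xi W}x\,\vartheta\Big),\qquad W=\operatorname{Td}(px)e^{qx}.$$

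The pair $(p,q)$ tends to $(1,0)$ as $\xi\to-\infty$, and equals $(\beta,a)$ for $r\ge\varepsilon$. Thus the model form is bounded on $\{r\geq\varepsilon\}$, which proves local integrability. On $\{r\le\varepsilon\}$, only the $dz\wedge d\bar z$ part of $\vartheta$ survives as $\varepsilon\to0$. Integration in $\xi$ gives the current of integration over $D$, multiplied by the second bracket of Theorem 2. ∎

## 7. Curves

*Proof of Theorem 3.* Apply the smooth formula to $(\omega_\varepsilon,h_\varepsilon)$. Near $P$ put $y=|z|^2\varepsilon^{-2/\beta}$. For bounded $y$,
$$\mathbf u_\varepsilon=\mathbf u(P)+\tfrac2\beta\nu_P\log\varepsilon+\mathbf U(y)+O_b(\varrho^\delta).$$
Here $\mathbf U$ depends only on $\beta,a,\Phi,\Psi$, and equals $\nu_P\log y$ for $y\geq1$. The curvature $\mathbf c_\varepsilon$ has integral $-\nu_P+O(\varepsilon^\delta)$ over $\{r\le\varepsilon\}$. So this region contributes
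$$-\langle\mathbf u(P),\nu_P\rangle-\tfrac2\beta\langle\nu_P,\nu_P\rangle\log\varepsilon-\int_{y\le1}\big\langle\mathbf U,\tfrac i{2\pi}\partial\bar\partial\mathbf U\big\rangle+o(1).$$
Theorem 1 now gives the stated formula, with some constant $\mathsf C$ depending only on $(\beta,a)$. We compute it on one example.

*The example.* Take the trivial bundle on $\mathbb P^1$, with $\sigma=1$ and
$$\omega=i\partial\bar\partial\log(1+|z|^{2\beta}),\qquad h=(y(1-y))^\alpha,\qquad y=\frac{|z|^{2\beta}}{1+|z|^{2\beta}},\qquad\alpha=\frac a\beta.$$
Both $0$ and $\infty$ have type $(\beta,a)$. Put $c=\alpha+\frac12$. We have $|\sigma|^2_{L^2}=\beta\,\Gamma(1+\alpha)^2/\Gamma(2+2\alpha)$.

*The spectrum.* On sections $z^kg(y)$, the Laplacian is the Jacobi operator
$$g\mapsto-W_k^{-1}\big(y(1-y)W_k\,g'\big)',\qquad W_k=y^{\alpha+k/\beta}(1-y)^{\alpha-k/\beta}.$$
For $k=0$ take the polynomial eigenfunctions. For $k\ge1$ take those that are $(1-y)^{k/\beta-\alpha}$ times a polynomial. Negative $k$ are obtained by $z\mapsto1/z$.

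At either cone point, in a local coordinate $z$, these sections $u$ have $u,\bar\partial u\in L^2$. Both $u$ and $h\,\partial_{\bar z}u$ are $o(1/|z|)$. Integration by parts against the core of §4 shows that they lie in the domain of $\Delta$. They are complete because the Jacobi polynomials are.

The nonzero eigenvalues are therefore $\ell^2-c^2$, in two series:

- $\ell=j+c$ with $j\ge1$, each once;
- $\ell=j+\frac12+k/\beta$ with $j\ge0$ and $k\ge1$, each twice.

*The determinant.* Near $s=0$,
$$(\ell^2-c^2)^{-s}=\tfrac12(\ell-c)^{-2s}+\tfrac12(\ell+c)^{-2s}-2s^2c^2\ell^{-2s-2}+O(s^2\ell^{-2\operatorname{Re}s-4}).$$
The sum $\sum\ell^{-2s-2}$ is regular at $s=0$ for the first series. For one copy of the second it equals $\beta/2s+O(1)$.

We use the Hurwitz formula $\partial_s\zeta_H(0,x)=\log\Gamma(x)-\frac12\log2\pi$. The first series contributes $\log\Gamma(2+2\alpha)-\log2\pi$ to $\zeta'(0)$. Writing $\mathsf Z=\partial_sZ_\beta(0,1-a)+\partial_sZ_\beta(0,a+\beta)$, the second contributes
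$$2\mathsf Z-2\log\Gamma(1+\alpha)+\log2\pi-2\beta c^2.$$
Hence
$$\mathcal L(\omega,h)=\log\beta+2\mathsf Z-2\beta c^2.\tag{13}$$
As the smooth reference we take the case $(\beta,a)=(1,0)$, for which (13) gives $4\zeta_R'(-1)-\frac12$.

*The local terms.* Put $\xi=\log|z|^2$ and $l_\beta=2\log(2\cosh\frac{\beta\xi}2)$. Let $\mathbf e=(1,0)$ and $\mathbf f=(1,\alpha)$. After integrating out the angle,
$$\mathbf u=(2\log\beta+l_1)\mathbf e-l_\beta\mathbf f,\qquad\mathbf c+\mathbf c_0=(l_\beta''\mathbf f+l_1''\mathbf e)\,d\xi.$$
At both cone points $\mathbf u(P)=2(\log\beta)\,\mathbf e$ and $\nu_P=\beta\mathbf f-\mathbf e$. We have
$$\int l_\beta''=2\beta,\qquad\int l_\beta l_\beta''=4\beta,\qquad\int(l_1l_\beta''-l_\beta l_1'')=0,\qquad\langle\mathbf f,\mathbf f\rangle=\frac{c^2}2-\frac1{24}.$$
The right side of the formula in Theorem 3 is therefore
$$\tfrac23\log\beta-2\beta c^2+\tfrac\beta6+\tfrac13+2\mathsf C(\beta,a).$$
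Comparison with (13) gives the stated value of $\mathsf C$. ∎

*Proof of Corollary 4.* The induced metric on $S$ has $a=(1-\beta)/2$, which always lies in $(-\beta,1)$. Take a smooth reference metric and its induced metric on $S$.

The vectors $\mathbf u,\mathbf c,\mathbf c_0,\nu_P$ are multiples of $(1,0)$ for $\mathcal O$, and the same multiples of $(1,-\frac12)$ for $S$. The quadratic form takes the values $\frac1{12}$ and $-\frac1{24}$ on these two vectors. So in $\mathcal L(S)+\frac12\mathcal L(\mathcal O)$, all terms on the right side of Theorem 3 cancel except the constants.

For $\mathcal O$, form $\sigma$ from $1$ and the basis of $H^1(X,\mathcal O)$ dual to the normalized differentials. The left side of Corollary 4 is then a fixed multiple of $\exp(-\mathcal L(S)-\frac12\mathcal L(\mathcal O))$. For smooth metrics it equals $c|\theta[p,q](0)|^2$ by [BN]. This proves the formula.

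Finally, $H^\bullet(X,S)=0$, so $\bar\partial$ is bijective on $S$-valued currents, and its inverse is given by the Szegő kernel. Our $d^{-1}$ is the restriction of that inverse. The identity $\Delta_S^{-1}=d^{-1}(d^{-1})^*$ is exactly the Green function formula that defines the Szegő extension in [KK, §3]. ∎
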